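\documentclass[11pt]{amsart}
\usepackage{amssymb}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{prop}[theorem]{Proposition}
\numberwithin{equation}{section}
\newcommand{\Q}{\mathbb Q}
\newcommand{\Z}{\mathbb Z}
\newcommand{\OO}{\mathcal O}
\newcommand{\bG}{\mathbf G}
\newcommand{\bA}{\mathbf A}
\newcommand{\bT}{\mathbf T}
\newcommand{\TT}{\mathbb T}
\newcommand{\cA}{\mathcal A}
\newcommand{\cM}{\mathcal M}
\newcommand{\cR}{\mathcal R}
\newcommand{\m}{\mathfrak m}
\newcommand{\GL}{\mathrm{GL}}
\newcommand{\SL}{\mathrm{SL}}
\newcommand{\U}{\mathrm U}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\ad}{ad}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\ev}{ev}
\DeclareMathOperator{\ob}{ob}
\DeclareMathOperator{\sgn}{sgn}

\begin{document}
\title[The irreducibility of Galois representations]{The irreducibility of Galois representations attached to automorphic forms for unitary groups}
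\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\section{Introduction}

\subsection{Polarized representations}
Let $F$ be a totally real field, $K$ a totally imaginary quadratic extension of $F$, and $c\in G_F$ a complex conjugation. For a representation $r$ of $G_K$, put $r^\bot(g)={}^tr(g^c)^{-1}$, where $g^c=cgc$. Given a character $\chi=\chi^c$, one calls $r$ \emph{polarized} when $r^\bot\simeq r\chi$. If $r$ is also absolutely irreducible, a matrix realizing this isomorphism is symmetric or antisymmetric, and $r$ is accordingly given the sign $+1$ or $-1$.

\subsection{The context}
Let $\Pi$ be a regular algebraic cuspidal automorphic representation of $\GL_n$ over $K$ with $\Pi^\vee\simeq\Pi\circ c$. It has a compatible system of semisimple Galois representations $\rho_{\Pi,\lambda}$ \cite[Thm.~2.1.1]{BLGGT}. They are polarized for $\chi=\omega^{n-1}$, where $\omega$ is the cyclotomic character.

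Bella\"iche and Chenevier \cite{BC} proved that each polarized irreducible factor of $\rho_{\Pi,\lambda}$ has sign $+1$. They had to speak of factors because the conjectured irreducibility of $\rho_{\Pi,\lambda}$ was unknown. Their theorem is silent about factors that are not polarized.

\subsection{The result}
We prove that conjecture.

\begin{theorem}\label{main}
For every $n$, every $\Pi$ as above and every finite place $\lambda$ of its coefficient field, $\rho_{\Pi,\lambda}$ is absolutely irreducible. The same holds for every regular algebraic, polarizable, cuspidal automorphic representation of $\GL_n$ over a CM or totally real field.
\end{theorem}

Thus $\rho_{\Pi,\lambda}$ itself always has a sign, and this sign is $+1$. Nothing is assumed about the weight, the local components, the residue characteristic or the residual representation. We prove nothing about representations that are not polarizable.

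The main external inputs are two theorems of Patrikis and Taylor \cite{PT} and the facts (A1)--(A3) of \S\ref{input}. The latter come from the stable trace formula; for the weighted fundamental lemma used in that theory, see \cite{HD}.

\subsection{Historical remarks}
Irreducibility at every $\lambda$ was known for $n\le3$ (Ribet, Taylor, Blasius--Rogawski), and under special hypotheses such as square-integrability at a finite place \cite{TY}. For arbitrary $\Pi$, Patrikis and Taylor \cite{PT} proved it for a set of primes of positive density, following a density one result for extremely regular weights in \cite{BLGGT}. After work of Calegari--Gee and Xia \cite{Xia}, Hui \cite{Hui} treated all but finitely many $\lambda$ for $n\le6$. Feng and Whitmore \cite{FW}, completed by Dai \cite{Dai}, obtained density one when $4\nmid n$ or $n/4$ is prime. These last results apply potential automorphy to the factors, which forces one to discard some primes. For non-polarizable representations in dimensions $3$ and $4$, see \cite{BH,Sha}.

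We borrow several ideas. Patching at a point of characteristic zero comes from Pan \cite{Pan} and Newton--Thorne \cite{NT}, and patched Galois cohomology from Sweeting \cite{Sw}. Dotto and Thorne \cite{DT} use tame families in rank two and control their reducible locus by class field theory. The reciprocity argument of \S\ref{obs} is modelled on Flach's \cite{Fl}, and the use of lattices on Ribet's method as developed in \cite{BCbook}. Lemma~\ref{crit} is in the spirit of \cite{BH}, and the reduction to (H3) follows \cite{Xia}. Places with trivial Frobenius and norm close to $1$ are those of Taylor's Ihara avoidance.

\subsection{Idea of the proof}
As in \cite{BC}, we deform $\Pi$ and then specialize, but we keep the weight fixed. We vary instead the tame ramification at places whose norm tends $p$-adically to $1$. Multiplicity one gives a family of pseudocharacters over a power series ring.

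This family is generically irreducible: otherwise its classical points would be endoscopic, and the trace formula would make $\Pi$ endoscopic. It is also irreducible in codimension one. Indeed a divisor of reducibility would have multiplicity one, whereas Poincar\'e duality on a Shimura variety makes the multiplicity even. The family is therefore a true representation. Let $\rho'$ be its fibre at the origin, which might not be semisimple.

We then bound the Selmer groups of $\ad\rho'$ and of $\rho'\psi^{-1}$ independently of $[F:\Q]$, for characters $\psi$ filling the gaps between the Hodge--Tate weights. If $\rho'$ were reducible, it would have a non-polarized subrepresentation. An Euler characteristic computation would then make one of these groups grow with $[F:\Q]$.

\subsection{Notations and conventions}
Let $p$ be the residue characteristic of $\lambda$. We identify $\overline\Q_p$ with $\mathbb C$, and fix a large finite extension $E/\Q_p$ with ring of integers $\OO$. The Hodge--Tate weight of $\omega$ is $-1$, and $\delta$ is the quadratic character of $K/F$. A representation is \emph{Lie-irreducible} if it is absolutely irreducible on every subgroup of finite index. From now on, ``polarized'' refers to $\chi=1$; a twist will reduce us to this case.

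\section{Sorites on patched representations}

\subsection{Auxiliary places}
Fix a finite set $S$ of finite places of $F$ containing those above $p$, and a non-principal ultrafilter on the integers $N$. Limits in $N$ are taken along it, and $\prod_N$ denotes an ultraproduct. Let $\bG\subset\bG_F$ be the ultrapowers of $G_K\subset G_F$. Continuous representations of $G_K$ are viewed as representations of $\bG$ through the limit map $\bG\to G_K$.

An \emph{auxiliary place} is a sequence $q=(q_N)$ of places of $K$ of degree one whose norms tend to $1$ in $\Z_p$. It has a Frobenius element $\phi_q\in\bG$ and a generator $\tau_q\in\bG$ of tame inertia. The letter $Q$ denotes a finite set of auxiliary places lying over distinct places of $F$.

A finite-dimensional $E$-representation of $\bG$ is \emph{patched} if it has a stable lattice whose finite quotients are ultraproducts of continuous representations of $G_K$ unramified outside $S\cup Q_N\cup Q_N^c$, for some $Q$. Cochains are defined in the same way: take the ultraproduct modulo $p^b$, pass to the limit in $b$, and invert $p$.

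Let $g\in\bG$ satisfy $\omega(g)=1$. Given countably many patched representations and cocycles, Chebotarev's theorem and a diagonal argument provide an auxiliary place $q$ where they are all unramified and where $\phi_q$ acts as $g$.

\subsection{Selmer groups}
Let $\Lambda$ be a power series ring over $E$, with maximal ideal $\m$. By a \emph{point} we mean either the origin $x=\m$ or an \emph{arc}, that is, a prime $y$ with $\dim\Lambda/y=1$. We write $k$ for its residue field. Every nonempty locally closed subset other than $\{x\}$ contains an arc.

A finite $\Lambda$-module $V$ with an action of $\bG$ is \emph{pure} if each $V/\m^jV$ is patched and de Rham above $p$, and its Jordan--H\"older factors are representations of $G_K$ that are pure of weight $0$ at every finite place. We also call pure the localizations and fibres of such modules. At an arc, Hodge--Tate weights mean those of the reduction of a lattice.

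\begin{lemma}\label{selmer}
Consider pure modules $V$ such that, at each auxiliary place, inertia acts trivially on the generalized eigenspace where Frobenius is $1$ modulo $\m$. They have a Selmer complex, which is exact in $V$ and commutes with localization. Its cohomology $H^i_f(K,V)$ is finitely generated and lies in degrees $0,1,2$. The group $H^1_f$ consists of the classes that are de Rham above $p$ and unramified outside $S$. Moreover:
\begin{enumerate}
\item[(i)] If $V$ is free at a point $y$, the complex is represented over $\Lambda_y$ by free modules $P^0\to P^1\to P^2$, of ranks $h^i=\dim H^i_f(V\otimes k)$, compatibly with base change.
\item[(ii)] For $V$ over $k$, the group $H^2_f(V)$ is dual to $H^1_f(V^*(1))$.
\end{enumerate}
The same holds over $F$ for $\bG_F$-modules. For such a module over $k$,
\begin{equation}\label{euler}
\chi_F(V):=h^1_F-h^0_F-h^2_F=\#\{\text{negative Hodge--Tate weights}\}-\sum_{v|\infty}\dim V^{c_v},
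\end{equation}
the weights being counted over all embeddings of $F$.
\end{lemma}

\begin{proof}
First let $V$ have finite length. Form the Selmer complex \cite{Nek} with local conditions $[C^0\to Z^1_f]$. Here $Z^1_f$ consists of all cocycles at the places of $S$ prime to $p$, of de Rham cocycles above $p$, and of cocycles with unramified class at auxiliary places. Purity gives $H^2=0$ at the first places and $H^1_g=H^1_f$ at the second. Thus $Z^1_f$ is left exact with additive dimension, hence exact.

Poitou--Tate duality and the Euler characteristic formula concern finite groups of order bounded in $N$, so they pass to the limit (compare \cite{Sw}). This gives (ii) and \eqref{euler}. There is no $H^3_f$, since $V^*(1)$ has no invariants.

In general, take the limit over the $V/\m^jV$. It is exact by Artin--Rees and has finitely generated cohomology by Nakayama's lemma. An exact functor commutes with tensor products by finite modules, so the complex is flat wherever $V$ is. This gives (i). At an arc, apply the finite length case to a lattice over the normalization $E'[[t]]$ of $\Lambda/y$.
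\end{proof}

We define $\chi_K$ likewise and record three consequences. If $V$ has no Hodge--Tate weight zero, then
\begin{equation}\label{eulerK}
\chi_K(V)=-\tfrac12\sum_{\tau:K\to\overline\Q_p}\ \sum_{h\in \mathrm{HT}_\tau(V)}\sgn(h).
\end{equation}
In particular $\chi_K(\Hom(\sigma',\sigma))=0$ when $\sigma,\sigma'$ are polarized with disjoint weights. If $\sigma$ is irreducible and polarized with distinct weights, then $h^0_F(\End\sigma)=0$ and $\chi_F(\End\sigma)\le0$. Equality holds exactly when each $c_v$ acts as minus the adjunction of a symmetric form. Finally, for $V\subset W$,
\begin{equation}\label{sub}
\chi(V)\le h^1(V)\le h^1(W)+h^0(W/V).
\end{equation}

\subsection{A criterion for irreducibility}
Up to conjugacy there are finitely many irreducible connected semisimple subgroups $H\subsetneq\SL_m$, and each has rank $<m-1$. The normalizer of $H$ in $\GL_m$ has identity component $H\cdot\mathbb G_m$. Hence the eigenvalues of its elements satisfy one of finitely many nontrivial relations $\prod\alpha_i^{a_i}=1$ with $\sum a_i=0$. Call a matrix \emph{general} if its eigenvalues satisfy none of these relations in any order.

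\begin{lemma}\label{crit}
Let $r$ be an algebraic twist of $\rho_{\Pi',\lambda}$, with $\Pi'$ regular algebraic, polarizable and cuspidal on $\GL_m$. If the factors of $r$ are Lie-irreducible and its image contains a general element, then $r$ is irreducible.
\end{lemma}

\begin{proof}
By \cite[Thm.~1.7]{PT}, some member $r_0$ of the compatible system is irreducible. If $r_0$ is not Lie-irreducible, it is induced, because its Hodge--Tate weights are distinct. By Jordan's lemma its trace then vanishes on a coset of an open subgroup, and by Chebotarev so does that of $r$. But any such coset spans $\prod\End r_a$, where the $r_a$ are the factors of $r$. This is a contradiction.

So $r_0$ is Lie-irreducible. Some Frobenius element is general, so the monodromy group of $r_0$ contains $\SL_m$. Suppose that $r$ has a factor $r_a$ of dimension $m_a<m$. The de Rham character $\det r_a$ comes from a Hecke character. The value at any $g$ of the corresponding character attached to $r_0$ is an eigenvalue of $\wedge^{m_a}r_0(g)$. Restricting to commutators, every element of $\SL_m$ would have the eigenvalue $1$ on $\wedge^{m_a}$. This is false.
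\end{proof}

\section{Tame families}

\subsection{Some special hypotheses}
Until \S\ref{removal} we assume $n\ge3$ and the following.
\begin{itemize}
\item[(H1)] $K/F$ is unramified at all finite places. The places of $S$ split in $K$ and include two of distinct residue characteristics different from $p$. The representation $\Pi$ is unramified outside $S$ and has Iwahori-fixed vectors above $S$.
\item[(H2)] There are characters $\mu$ and $\psi_j$, crystalline above $p$ and unramified elsewhere, with $\mu\mu^c=\omega^{-1}$ and $\psi_j^\bot=\psi_j$. Put
$$\rho=\rho_{\Pi,\lambda}\,\mu^{1-n},\qquad \tilde\rho=\rho\oplus\bigoplus_j\psi_j ,$$
so that $\rho^\bot\simeq\rho$. At every embedding, the Hodge--Tate weights of $\tilde\rho$ are $-\kappa,-\kappa+1,\dots,\kappa$. Each $\rho\oplus\psi_j$ is automorphic for the group $\U(n+1)$ defined below.
\end{itemize}

Choose a finite Galois extension $L/F$ containing $K$ such that $G_L$ and $G_{L(\mu_{p^\infty})}$ have connected Zariski closure under $\tilde\rho$. Let $\bG^0\supset\Gamma$ be their preimages in $\bG$. By Sen's theorem, the weights of a maximal torus of the first closure are distinct. They remain distinct on the second, since by purity no ratio of two of them is a nonzero rational power of $\omega$. So $\Gamma$ contains \emph{regular} elements, meaning elements with distinct eigenvalues on $\tilde\rho$, and $\rho$ has the same factors under $\Gamma$ as under $G_L$.

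Let $\Sigma$ be the set of these factors. The group $G_F$ permutes it, with $c$ acting by $\bot$.
\begin{itemize}
\item[(H3)] The image of $G_F$ in $\mathfrak S(\Sigma)$ is generated by complex conjugations.
\item[(H4)] Each conjugacy class of complex conjugations in this image arises from at least $\nu=2\kappa+2n^2+2n+2$ real places.
\end{itemize}
A \emph{Taylor--Wiles place} is an auxiliary place $q$ with $\phi_q\in\Gamma$ regular, together with an ordering of the eigenvalues of $\rho(\phi_q)$. We write $\psi$ for any one of the $\psi_j$.

\subsection{Classical points}\label{input}
Let $\U(m)$ be the unitary group of the form $\sum z_i\bar z_i$. Take the level $U$ to be hyperspecial outside $S$, Iwahori above $p$, and the pro-unipotent radical of an Iwahori at the other places of $S$. It is neat. We shall shrink it only at split places.

A \emph{classical point} is an Arthur parameter for $\U(m)$ of the weight and level under consideration, whether or not it occurs. We identify it with its Galois representation twisted by $\mu^{1-m}$, which satisfies $r^\bot\simeq r$. Its \emph{weight} is its family of sets of Hodge--Tate weights. A tempered point is a direct sum of cuspidal points. We use the following known facts.

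\begin{itemize}
\item[(A1)] Classical points are semistable above $p$, and compatible up to semisimplification with the local Langlands correspondence at split places prime to $p$. Tempered points are pure of weight $0$ at all finite places, and their split local components are tempered \cite{BLGGT,Car}. A non-tempered point has, at each unramified place $v$, two Frobenius eigenvalues with ratio $\mathrm Nv$.
\item[(A2)] Every automorphic representation $\pi$ of $\U(m)$ of our level has a parameter. A tempered parameter determines $\pi$. Its multiplicity $m_P\in\{0,1\}$ depends only on the list $P$ of the weights of its cuspidal summands, and is $1$ if it is cuspidal. This is Arthur's multiplicity formula \cite{Lab,Mok,KMSW}.
\item[(A3)] Let $\mathrm{Sh}$ be the Shimura variety over $K$ of the unitary group of the form $\mathrm{diag}(a,a,1,\dots,1)$ in $n$ variables, where $a\in F$ is negative at exactly one real place. This group agrees with $\U(n)$ at all finite places, and $\mathrm{Sh}$ is projective of dimension $d=2(n-2)$. The Hecke eigensystems in its cohomology are classical points. At a cuspidal point $r$ the cohomology lies in degree $d$. Up to semisimplification it is $\pi_f^U\otimes(\wedge^2r\otimes\eta)$, for a fixed character $\eta$ and a suitable normalization of the Shimura datum. This is the stable case of Kottwitz's description (\cite{KSZ} with \cite{Lab}; compare \cite{SS}). Finally, $g\mapsto\bar g$ is induced by a $c$-semilinear automorphism of the tower $\mathrm{Sh}$ \cite{BG}.
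\end{itemize}

\subsection{Patched automorphic forms}
Let $x$ denote the classical point $\rho$ (so $m=n$) or $\rho\oplus\psi$ (so $m=n+1$). It will be the origin of our families. Let $Q$ be a set of auxiliary places, each with an ordering of the eigenvalues of $x(\phi_q)$. At Taylor--Wiles places, that of $\psi$ comes last.

At each $q_N$, shrink $U$ to the kernel of the map from the Iwahori subgroup onto the largest $p$-quotient of the diagonal torus over the residue field. Let $\Delta_N$ be the product of these quotients. The module $M_N$ of $\OO$-integral forms on $\U(m)$ of this level, and of the weight of $x$, is free over $\OO[\Delta_N]$.

Let $\TT$ be the ultraproduct of the commutative algebras generated by the spherical operators at split places, the Bernstein operators $X_{q,i}^{\pm1}$ and the diamond operators $Y_{q,i}$, for $1\le i\le m$. Normalize $(X_{q,i},Y_{q,i})_i$ so that their joint eigenvalues at a point $r$ are the values at $(\phi_q,\tau_q)$ of the local constituents of $r$, in some order. Put $s_{q,i}=\log Y_{q,i}$ and $\Lambda=E[[s_{q,i}]]$. If $\mathfrak a$ is the augmentation ideal of $\OO[\Delta_N]$, set
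$$\tilde M_j=\Q\otimes\varprojlim_b\prod_N M_N/(p^b,\mathfrak a^j),\qquad \hat M_Q=\varprojlim_j\,(\tilde M_j)_x ,$$
where we localize at the character $x$ of $\TT$. The module $\hat M_Q$ is complete and flat over $\Lambda$.

We apply the same construction in two other cases. For a decomposition $P$ of the weight into weights of ranks $m_i$, let $M_{P,N}$ be the tensor product of the modules for the $\U(m_i)$, summed over the shuffles of $\{1,\dots,m\}$ at each $q$. The algebra $\TT$ acts on it through $r=\bigoplus r_i$, and we obtain $\hat M_P$. For $m=n$, let $C_N$ be the perfect complex of $\OO[\Delta_N]$-modules computing the cohomology of $\mathrm{Sh}$. Taking cohomology before localizing, we obtain $\hat H$, with its action of $\bG$.

\begin{lemma}\label{patch}
\begin{enumerate}
\item[(i)] For $q\in Q$, the group $\mathfrak S_m$ acts on $\tilde M_j$, permuting the $X_{q,i}$ and the $s_{q,i}$. Its invariants in $\tilde M_j/(s_{q,i})_i$ form the module of level $Q-\{q\}$.
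\item[(ii)] If $q$ is a Taylor--Wiles place, then $\hat M_Q/(s_{q,i})_i\simeq\hat M_{Q-\{q\}}$. If all places of $Q$ are such, then $\hat M_Q$, $\hat M_P$ and $\hat H$ are finite free, and reduce modulo $\m$ to the $x$-parts at level $U$.
\item[(iii)] In this last case, consider finitely many of the modules or complexes above, each with an operator $A$ commuting with $\TT$. Suppose that the $\OO[\Delta_N]$-valued traces of the operators $tA$ satisfy a linear relation with constant coefficients, for all $t$ in an ideal of $\TT$. Then the $\Lambda$-valued traces satisfy the same relation.
\end{enumerate}
\end{lemma}

\begin{proof}
In the quadratic relations of the Hecke algebra at $q_N$, the constant term tends to $1$. The coefficient of the linear term is a multiple of the sum over a cyclic subgroup of $\Delta_N$ of unbounded order, so it tends to $0$ modulo $\mathfrak a^j$. In the limit, the Hecke algebra therefore acts through the group $\langle X_{q,i},Y_{q,i}\rangle\rtimes\mathfrak S_m$. Diamond coinvariants give the Iwahori level, whose index in the hyperspecial level tends to $m!$. This proves (i).

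Where the discriminant $D_q$ of the $X_{q,i}$ is invertible, $\mathfrak S_m$ acts freely. Galois descent and flatness give (ii). For $\hat H$ one argues by d\'evissage, since the $x$-part at level $U$ lies in degree $d$.

Freeness of the action also shows that a power of $D_q$ lies in the two-sided ideal generated by $\sum_{w\in\mathfrak S_m}w$. So a power of $\prod D_q$ has finite rank on $\tilde M_j$. Hence some $z\in\TT\otimes E$ acts on each of the given modules as the projector onto its $x$-part. Modulo $(p^b,\mathfrak a^j)$, a fixed integral multiple of $z$ has image in a fixed finitely generated module. The traces of $ztA$ thus converge to the trace of $tA$ on $\hat M/\m^j$.

For $C_N$, such a multiple kills the cohomology modulo $(p^b,\mathfrak a^j)$ outside degree $d$, and maps that of degree $d$ into the image of a lattice in $\hat H/\m^j$. By truncation, a fixed power of it factors up to homotopy through this lattice, up to a power of $p$ independent of $b$ and $N$. The trace is then computed in the same way.
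\end{proof}

\subsection{The families of Galois representations}
Consider the finitely many classical points of level $Q_N$ that are congruent to $x$. Let $R_N$ be the $\OO$-algebra generated by the coefficients of their characteristic polynomials, and $A_N$ the $R_N$-algebra generated by the image of $G_K$ in their product.

This image has a bounded number of topological generators, since it is pro-$p$ on a fixed open subgroup and is ramified at boundedly many places. By the finiteness theorems for invariants of matrices \cite{Don}, $R_N$ has a bounded number of algebra generators and $A_N$ a bounded number of module generators over $R_N$.

Take ultraproducts and extend scalars along $\prod_N\OO\to E$. Adjoin the ordered roots $X_{q,i}$ of the characteristic polynomials at the Taylor--Wiles places of $Q$, and localize at $x$. We get a local $E$-algebra $\bT$, with residue field $E$ and finitely generated maximal ideal, and a finite Cayley--Hamilton $\bT$-algebra $\bA$. The ring $\bT$ acts on $\hat M_Q$ and on the $\hat M_P$. We have $\tr(g^c)=\tr(g^{-1})$, and two further properties.
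\begin{itemize}
\item Every $\bA$-module of finite length is pure. Indeed, the finite quotients of a lattice in it are modules over almost all the $A_N$. So it is patched, and it is semistable by Liu's theorem \cite{Liu}. Its factors are those of $x$.
\item At a Taylor--Wiles place, $\phi_q$ has idempotents $e_{q,i}$ with $e_{q,i}\bA e_{q,i}=\bT$, and $\tau_q$ acts on $e_{q,i}$ by the scalar $Y_{q,i}$. By (A1), these identities hold at all classical points where no $X_{q,i}$ equals $X_{q,j}$ or $\mathrm Nq\cdot X_{q,j}$, for $j\neq i$.
\end{itemize}

Unless stated otherwise, $Q$ now consists of Taylor--Wiles places. Fix one of them, write $e_i$ for its idempotents, and let $J_{ij}$ be the ideal generated by $\tr(e_i\bA e_j\bA)$.

By (A2), the Hecke algebra at $S$ acts absolutely irreducibly on $\hat M_Q/\m$. So it generates $\End_\Lambda\hat M_Q$, and $\bT$ acts by scalars. For $m=n$ we write $\Lambda_Q$ for $\Lambda$, and obtain $\ev:\bT\to\Lambda_Q$ and a pseudocharacter $\rho_Q$. These are compatible with the restrictions $\Lambda_{Q'}\to\Lambda_Q$ for $Q'\supset Q$. For $m=n+1$, the module $\hat M_P$ of the decomposition $\rho\oplus\psi$, taken modulo the $s_{q,n+1}$, gives $\ev:\bT\to\Lambda_Q$ with pseudocharacter $\rho_Q\oplus\psi$.

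At a point $y$ we get a semisimple representation $\rho_y$. Its factors are absolutely irreducible, and $e_i,e_j$ belong to the same factor exactly when $J_{ij}$ does not vanish at $y$. The factors of $\rho_y|_\Gamma$ define a partition of $\Sigma$. They are Lie-irreducible, because passing to a subgroup of finite index in $\Gamma$ does not change $\Sigma$.

Write $\sigma_a$ for the factors at $y$ of $\rho_Q$ or of $\rho_Q\oplus\psi$, and $V_{ab}=\Hom(\sigma_b,\sigma_a)$.

\begin{lemma}\label{split}
Suppose $H^1_f(K,V_{ab})=0$ for all $a\ne b$. Then some $h\in\bT$, nonzero at $y$, kills $J_{ij}$ whenever $e_i,e_j$ belong to different factors. This remains true if the level includes another auxiliary place $q$, provided that $\phi_q,\phi_{q^c}$ have no eigenvalue $1$ on the $V_{ab}$.
\end{lemma}

\begin{proof}
The radical of $\bA\otimes k$ is the sum of its off-diagonal blocks. If it is nonzero, its quotient by its square gives a non-split extension between two distinct factors. This extension is de Rham, and $V_{ab}$ has no cohomology at the auxiliary places, so we get a nonzero Selmer class. Hence the off-diagonal blocks vanish, and Nakayama's lemma applies.
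\end{proof}

\begin{prop}\label{stable}
Consider the condition: at some arc there are at least two factors, all irreducible under $\Gamma$, and $H^1_f(K,V_{ab})=0$ for $a\neq b$.
\begin{enumerate}
\item[(i)] The family $\rho_Q$ does not satisfy it.
\item[(ii)] If $\rho_Q\oplus\psi$ satisfies it, then $\bT$ acts through $\ev$ on the module $\hat M_Q/(s_{q,n+1})_q$ for $\U(n+1)$.
\end{enumerate}
\end{prop}

\begin{proof}
Assume the condition. We first find $h\in\TT$ with $\ev(h)\ne0$ that vanishes at all cuspidal points. Take the product, cleared of denominators, of three elements.
\begin{itemize}
\item The element of Lemma~\ref{split}.
\item Gram determinants for the trace form expressing that certain $m!$-th powers of elements of $\bG$ span each $\End\sigma_a$.
\item A polynomial expressing that some $\tau_q$ is general. Its image under $\ev$ is nonzero, because the $s_{q,i}$ with $i\le n$ are independent.
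\end{itemize}
A classical point where $h\neq0$ is reducible. Its factors are not induced, hence are Lie-irreducible. By Lemma~\ref{crit} it is not cuspidal.

We may also make $h$ vanish at non-tempered points, by multiplying it by the product of the $\alpha-\mathrm Nv\cdot\beta$ over pairs of Frobenius eigenvalues at a fixed place $v$. This product is nonzero at $x$ by purity.

At a tempered point with list of weights $P$, the local components at $S$ and $Q$ are fully induced. By the geometric lemma, the trace of $t\in\TT$ on their invariants is a positive constant, depending only on the ranks, times the corresponding trace in $M_{P,N}$. By (A2) and induction on the number of summands, there are rational numbers $c_P$ such that
$$\tr(t\,|\,M_N)=\sum_P c_P\tr(t\,|\,M_{P,N})\qquad(t\in h\TT).$$
The sum is over decompositions with at least two parts, and $c_P\ne0$ if $P$ has two parts and $m_P=1$. By Lemma~\ref{patch}, this relation holds for the patched modules.

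By Jacquet--Shalika, $\hat M_P\neq0$ only if the isobaric representation attached to $x$ decomposes according to $P$. In case (i) this never happens, so $\ev(h)=0$, a contradiction. In case (ii) exactly one $P$ contributes. If $\ev'$ is the character by which $\bT$ acts, we get $\ev'(ht)=C\ev(ht)$ for all $t$, with $C\ne0$. Hence $\ev'=\ev$.
\end{proof}

\subsection{Obstructions}\label{obs}
A \emph{test algebra} at a point $y$ is a $k$-algebra $\cA$ of one of two types.
\begin{itemize}
\item[(a)] $y=x$, and $\cA$ is the span of $r(\Gamma)$, where $r=\rho|_{\bG^0}$.
\item[(b)] $\cA=\mathfrak l\oplus\mathfrak n$ is spanned by a pure representation $r:\bG\to\cA^\times$. Here $\mathfrak l=\prod\End\sigma_a$, all $\sigma_a$ are polarized and irreducible under $\Gamma$, and $\mathfrak n$ is a square-zero ideal which is a sum of copies of the $V_{ab}$, $a\ne b$. We require that $g\mapsto(g^c)^{-1}$ induce an anti-involution of $\cA$.
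\end{itemize}
In both cases $\bG_F$ acts on $\cA$: the group $\bG$ by conjugation, and $c$ by minus the anti-involution. In case (b), $\Gamma$ also spans $\cA$, since $V_{ab}^\Gamma=0$ makes restriction to $\Gamma$ injective on $H^1(V_{ab})$. Moreover $h^0_F(\cA)=h^0_F(\mathfrak l)=0$ and $\chi_F(\cA)\le0$, so that
\begin{equation}\label{lower}
h^2_F(\cA)\ge h^1_F(\cA)\ge h^1_F(\mathfrak n).
\end{equation}

Let $Q'\supset Q$. A vector $u=(u_{q,i})\in k^{nQ'}$ is viewed as the derivation $\sum u_{q,i}\,\partial/\partial s_{q,i}$ of $\Lambda_{Q'}$ at $y$. Define $\ob(u)\in H^2_f(F,\cA)$ as the linear form
$$\xi\longmapsto\sum_{q,i}u_{q,i}\langle e_{q,i},\xi(\phi_q)\rangle\qquad\text{on } H^1_f(F,\cA^*(1)).$$
Suppose that a class in $H^1(F,\cA)$ satisfies the local conditions at $S$ and has residue $\sum_iu_{q,i}e_{q,i}$ at each $q$. Global reciprocity then gives $\ob(u)=0$. The same applies in quotients of $\cA$.

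In particular $\ob(u)=0$ if $r$ \emph{lifts in the direction $u$}. By this we mean that it has a pure lift to $\cA[\epsilon]^\times$ whose inertia eigenvalues at $Q'$ and $Q'^c$ are those of the family along $u$.

\begin{lemma}\label{flach}
For $Q'$ large enough, $\ob$ is surjective.
\end{lemma}

\begin{proof}
Otherwise some $\xi\ne0$ is killed by $\ob(u)$ for all $Q'$ and $u$. By Chebotarev, $\langle e_i(g),\xi(g)\rangle=0$ for all regular $g\in\Gamma$ and $i\le n$, where the $e_i(g)$ are the idempotents of $r(g)$. Also $\langle1,\xi(g)\rangle=0$, because $H^1_f(F,\delta(1))=0$ by Dirichlet's unit theorem. Thus
\begin{equation}\label{van}
\langle r(g),\xi(g)\rangle=0\quad\text{for all regular }g\in\Gamma .
\end{equation}

Let $H$ and $\bar H$ be the Zariski closures over $k$ of the images of $\bG^0$ under $(\xi,r,\tilde\rho,\omega)$ and $(r,\tilde\rho,\omega)$. By purity, no nonzero power of $\omega$ occurs in a tensor construction on $r$ and $\tilde\rho$, even on a subgroup of finite index. So $\bar H$ contains a central $\mathbb G_m$ acting on $\cA^*(1)$ by homotheties.

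Algebraic cocycles of $\bar H$ in $\cA^*(1)$ are therefore coboundaries. Hence $Z=\ker(H\to\bar H)\subset\cA^*$ is nonzero. It consists of commutators, so it lies in the closure $H_1$ of $\Gamma$. Regular elements are dense in $H_1$, since the closure of $\tilde\rho(\Gamma)$ is connected. Thus \eqref{van} holds on $H_1$. Translating by $z\in Z$ gives $\langle r(g),z\rangle=0$ for all $g\in\Gamma$. So $z=0$, a contradiction.
\end{proof}

Call an arc \emph{good} if the factors of $\rho_y|_\Gamma$ are stable under $\bG$ and polarized.

\begin{lemma}\label{good}
For $Q$ large, the arcs that are not good lie in a closed subset of codimension at least $\nu-n$.
\end{lemma}

\begin{proof}
Suppose $y$ is not good. By (H3), some part $I$ of the corresponding partition of $\Sigma$ is moved by a complex conjugation. Let $O$ be the orbit of $I$. The partial traces $(\tr|_J)_{J\in O}$ map the test algebra of type (a) onto a direct summand $W$ of the $G_F$-module $E^O\otimes\delta$. That complex conjugation has a nonzero fixed vector in $W$. By \eqref{euler} and (H4), $h^2_F(W)\ge\nu-n$.

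For $J\in O$, let $d_J:\bG^0\to E'[[t]]^\times$ be the determinant of the corresponding factor of $\rho_y$. Each coefficient of the series $\log(d_J/d_J(0))$, $J\in O$, defines a de Rham class in $H^1(F,E'^O\otimes\delta)$. Its residue at $q$ is the same coefficient of $(\sum_{i\in J}s_{q,i})_J$. By reciprocity, $y$ lies in the linear subspace $\ker(E^{nQ}\to H^2_f(F,W))$ of the coordinates $s_{q,i}$. For $Q$ large this has codimension $h^2_F(W)$, by Lemma~\ref{flach}. There are finitely many possibilities for $I$.
\end{proof}

\begin{lemma}\label{generic}
Let $y$ be an arc at which the factors $\sigma_a$ of $\rho_Q$, or of $\rho_Q\oplus\psi$, are polarized and irreducible under $\Gamma$. Suppose that for all $Q'\supset Q$ they extend to summands of the family over $\Lambda_{Q',y}$. Let $a\ne b$ and $e=h^1_K(V_{ab})$. Then the Selmer complex of $V_{ab}$ over $\Lambda_{Q',y}$ is given by an $e\times e$ matrix $A$. For $Q'$ large, the entries of $A$ are part of a regular system of parameters.
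\end{lemma}

\begin{proof}
The matrix is square because $h^0=\chi=0$. The universal extensions of $\sigma_b$ by $\sigma_a$ and of $\sigma_a$ by $\sigma_b$ define a test algebra $\cA$ of type (b), with $h^1_F(\mathfrak n)=e^2$. If $u(A)=0$, all Selmer classes lift to first order along $u$. Then $r$ lifts in the direction $u$, and $\ob(u)=0$. By Lemma~\ref{flach} and \eqref{lower}, the map $u\mapsto u(A)$ has rank at least $e^2$.
\end{proof}

\section{Proof of the main theorem}

We enlarge $Q$ freely. In particular we assume that Lemma~\ref{good} applies and that $|Q|>\nu$.

\subsection{The generic point}

\begin{prop}\label{gen}
For $Q$ large, $\rho_Q$ is generically irreducible.
\end{prop}

\begin{proof}
Choose $Q$ so that the generic number of factors is minimal. It is then the same for all $Q'\supset Q$. Suppose that it exceeds $1$, and take a good arc where the factors are the generic ones. By Lemma~\ref{generic}, for $Q'$ large the Selmer matrices of all the $V_{ab}$ have nonzero determinant. A general arc of $\Lambda_{Q'}$ then contradicts Proposition~\ref{stable}(i).
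\end{proof}

We may now regard $\rho_Q$ as a representation over $\mathrm{Frac}\,\Lambda_Q$. In a basis adapted to the $e_i$, the $\Lambda_Q$-span of its image is a matrix $(\mathfrak a_{ij})$ of nonzero fractional ideals, with $\mathfrak a_{ij}\mathfrak a_{ji}=J_{ij}\Lambda_Q$.

\subsection{Codimension one}

\begin{prop}\label{div}
For $Q$ large, $\rho_Q$ is irreducible in codimension one.
\end{prop}

\begin{proof}
Let $g_Q$ be the product of the greatest common divisors of the ideals $J_{ij}\Lambda_Q$. For $Q'\supset Q$, the restriction of each divisor for $Q'$ divides the one for $Q$. Choose $Q$ so that $g_Q$ has the fewest prime factors counted with multiplicity and, subject to this, the most distinct ones. Restriction is then a bijection on prime factors for all $Q'\supset Q$, and it preserves their multiplicities in each $J_{ij}$. We suppose that $g_Q$ has a prime factor $t$, and reach a contradiction in three steps.

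\emph{Step 1: there are two factors along $t=0$, and their ideal of reducibility is $(t)$.} Take a good arc $y$ on this divisor at which $dt\ne0$ and each $J_{ij}$ is generated by a power of $t$. For $Q'\supset Q$, let $t'$ be the prime factor restricting to $t$. Over $\Lambda_{Q',y}$, each $J_{ij}$ is generated by the same power of $t'$.

After a diagonal conjugation, each $\mathfrak a_{ij}$ is thus generated by a power of $t'$. So the span of the image is a free algebra whose structure constants are powers of $t'$. Its fibre at $y$ does not depend on $Q'$. The quotient $\cA$ of this fibre by the square of its radical is a test algebra of type (b). Its representation lifts in every direction $u$ with $u(t')=0$. By Lemma~\ref{flach}, $h^2_F(\cA)\le1$.

Join two factors by an edge when $V_{ab}$ occurs in $\mathfrak n$. This graph is connected, since all the $\mathfrak a_{ij}$ are nonzero. Each edge contributes at least $1$ to $h^1_F(\mathfrak n)$. By \eqref{lower}, there are exactly two factors $\sigma_1,\sigma_2$, and $h^2_F(\cA)=1$.

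The structure constants are now $1$ and $t'^e$, for some $e\geq 1$. If $e\ge2$, they are constant to first order in every direction, and $h^2_F(\cA)=0$. Hence $e=1$.

\emph{Step 2: over $\Lambda_{(t)}$, no lattice $L$ in $\wedge^2\rho_Q$ satisfies $L^\bot\simeq L$.} Modulo $t$, the variables $s_{q,i}$ are linearly independent over $\Q$ for all but at most one $q$. So the monodromy group at the generic point of the divisor contains a maximal torus, and is $\GL(\sigma_1)\times\GL(\sigma_2)$. The nonzero representations among $\wedge^2\sigma_1$, $\sigma_1\otimes\sigma_2$, $\wedge^2\sigma_2$ are therefore irreducible, distinct and polarized. There are at least two of them, since $n\ge3$.

Fix the polarization form, and let $L^\vee$ be the dual lattice. The class $[L^\vee]-[L]$ in the residual Grothendieck group is independent of $L$ modulo $2$, because changing $L$ adds a class of the form $z+z^\bot$. If $L^\bot\simeq L$, this class is a multiple of $[L/tL]$.

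By Step 1, the lattices in $\rho_Q$ are, up to scalars, $L_0\supset L_1\supset tL_0$, with successive quotients $\sigma_2$ and $\sigma_1$. Duality exchanges the two classes, so we may scale the form so that $L_0^\vee=L_1$. For $L=\wedge^2L_0$, the class is then $[\sigma_1\otimes\sigma_2]$ modulo $2$. This is not a multiple of $[L/tL]$ modulo $2$.

\emph{Step 3: the Shimura variety provides such a lattice.} Let $h\in\TT$ be a product of elements of all the $J_{ij}$, cleared of denominators, with $\ev(h)\ne0$. It vanishes at every reducible classical point. For $z\in h\TT$ and $g\in\bG$, (A2) and (A3) give
$$\tr(zg\,|\,C_N)=\eta(g)\tr\bigl(z\cdot\tr\wedge^2r(g)\,|\,M_N\bigr).$$
By Lemma~\ref{patch}, the same identity holds for $\hat H$ and $\hat M_Q$. Their ranks are in the ratio $\binom n2$. Taking $g=1$ shows that $\ev$ is the only eigensystem of $\TT$ on the generic fibre of $\hat H$.

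Lifting matrix units from the Hecke algebra at $S$, we get $\hat H\otimes\eta^{-1}\simeq L^{\oplus f}$, with $L$ of rank $\binom n2$. The identity for general $g$ shows that $L$ is a lattice in the irreducible representation $\wedge^2\rho_Q$.

The automorphism in (A3) changes the coefficient system into its dual. After composition with an adelic translation, it preserves our level and acts at split places by $g\mapsto w_0\,{}^tg^{-1}w_0$, where $w_0$ is the long Weyl element. Combine it with Poincar\'e duality and with the action of $w_0\in\mathfrak S_n$ at each $q$. We get a $\Lambda$-bilinear pairing, compatible with $\bot$, for which the spherical Hecke operators are self-adjoint.

This pairing is perfect on the direct sum of the modules $\hat H$ attached to all orderings at $Q$. Indeed, modulo $\m$ it is Poincar\'e duality on a generalized eigenspace of self-adjoint operators. Different orderings give different generic spherical eigensystems, as one sees on the traces of the $\phi_q^i\tau_q$. So the summands are orthogonal, and $\hat H$ is self-dual.

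By Krull--Schmidt, $L^\bot$ is isomorphic over $\Lambda_{(t)}$ to a twist of $L$ by a character. The twist is trivial, since $\wedge^2\rho_Q$ is polarized and has connected monodromy. This contradicts Step 2.
\end{proof}

\subsection{The adjoint Selmer group}
As $\Lambda_Q$ is factorial, we may conjugate so that the $\mathfrak a_{1j}$ are integral with no common factor. Then all the $\mathfrak a_{ij}$ are integral, and we obtain
$$\rho_Q:\bG\longrightarrow\GL_n(\Lambda_Q).$$
Two free lattices in it are homothetic, since they are so in codimension one. Hence $\rho_Q^\bot\simeq\rho_Q$ over $\Lambda_Q$, and $\rho_{Q'}$ restricts to $\rho_Q$. Write $\rho'_y$ for the fibre at $y$, and $\rho'=\rho'_x$. The semisimplification of $\rho'$ is $\rho$.

\begin{prop}\label{adj}
\begin{enumerate}
\item[(i)] $H^2_f(F,\ad\rho_Q)=0$, and each $c_v$ acts on $\ad\rho_Q$ as minus the adjunction of a symmetric form. In particular $h^1_F(\ad\rho')\le n$.
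\item[(ii)] If $\rho'_y$ is reducible, it has an irreducible subrepresentation that is not polarized. In particular, at a good arc $\rho_y$ is irreducible and $h^1_F(\ad\rho_y)=0$.
\end{enumerate}
\end{prop}

\begin{proof}
At a good irreducible arc, $\End\rho_y$ is a test algebra whose representation lifts in all directions. So $h^2=0$ there. Since $h^0=0$ and $\chi\le0$, we get $\chi=0$, whence the assertion on $c_v$. It follows that the support of $H^2_f$ has codimension at least $2$.

At any good arc $h^0=0$, so $H^2_f$ is locally the cokernel of a square matrix. Its support would have codimension at most $1$ there. Hence the support contains no good arc, and has codimension at least $\nu-n>n+1$.

At the origin, $H^2_f$ is the cokernel of a matrix of size $h^2\times(h^2+h^0)$. Here $h^0\le n$, since endomorphisms of $\rho'$ commute with a regular element. By Macaulay's bound, such a cokernel is zero or has support of codimension at most $n+1$. This proves (i).

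The factors of $\rho'_y$ are distinct, so a polarized irreducible subrepresentation is non-degenerate and splits off. If all irreducible subrepresentations are polarized, then $\rho'_y$ is a direct sum of polarized factors. By (i) and \eqref{eulerK}, all the $H^1_f(K,V_{ab})$ vanish. Lemma~\ref{split} and Proposition~\ref{gen} then force $\rho'_y$ to be irreducible.
\end{proof}

\subsection{The Selmer group of $\rho'\psi^{-1}$}

\begin{prop}\label{twist}
We have $h^1_K(\rho'\psi^{-1})\le1$.
\end{prop}

We suppose the contrary throughout this subsection, and put $V=\rho_Q\psi^{-1}$.

\subsubsection{Choice of an arc}
The Selmer complex of $V$ is a square matrix. The locus where its corank is at least $2$ contains the origin and has codimension at most $4$. So it contains a good arc.

Enlarge $Q$ so that Lemma~\ref{generic} applies at this arc, and add two more Taylor--Wiles places $q_0,q_1$. The local matrix entries and the new variables are then part of a regular system of parameters. Thus the determinant of the matrix is nonzero. There is also an arc $y$ at which $\rho_y$ is irreducible under $\Gamma$ and
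\begin{itemize}
\item $h^1_K(V_y)=h^2_K(V_y)=2$;
\item the $s_{q_0,i}$ are distinct, and $s_{q_0,1}=0$;
\item $s_{q_1,1}=\dots=s_{q_1,n}\neq0$.
\end{itemize}
We now fix $Q$ and $y$, and write $\Lambda=\Lambda_Q$. Proposition~\ref{stable}(ii) applies, by considering a general arc.

\subsubsection{Choice of a non-regular place}
Let $\pi$ be the automorphic representation of $\U(n+1)$ attached to $\rho\oplus\psi$, and $f_0\ne0$ a $U$-fixed form in $\pi^\vee$. Fix a split place $\ell\notin S$. By the theory of the Kirillov model, some vector of $\pi_\ell^\vee$ generates under $\GL_n(\OO_\ell)$ the inflation of a cuspidal representation of the finite group.

By weak approximation, some form $f\in\pi^\vee$ with this component at $\ell$ has nonzero restriction to $\U(n)$ (compare \cite{Pra}). So $f$ has a nonzero period $\mathcal P(f)$ against a form in an automorphic representation $\sigma$ of $\U(n)$, with $\sigma_\ell$ supercuspidal of depth zero. The base change of $\sigma$ is cuspidal. Its Galois representation $r_\sigma$ has no eigenvalue $1$ on some inertia element $\iota$ at $\ell$.

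Let $\Gamma_y$ be the kernel of $(\rho_y,\psi,\mu,\omega)$. Consider the four representations $V_y$, $V_y^*(1)$ and their conjugates $V_y^*$, $V_y(1)$. The element $\tau_{q_1}$ is central modulo $\Gamma_y$ and acts on each by a scalar different from $1$. They are absolutely irreducible, and are distinguished by this scalar and by purity. Hence their Selmer classes restrict injectively to $\Gamma_y$, and bases of the four Selmer groups take jointly Zariski-dense values there.

The element $\tau_{q_0}$ has one-dimensional coinvariants on each of the four. Its own cocycle values vanish in these coinvariants, as there is no local cohomology at $q_0$. Take $g\in\Gamma_y$ general and $a$ a sufficiently divisible positive integer. Choose an auxiliary place $q$ at which Frobenius acts as $\tau_{q_0}g^a\iota$. Then:
\begin{itemize}
\item[(Q1)] $\rho_y(\phi_q)$ has distinct eigenvalues, one of which is $1$. The representations $\rho,\psi,\mu$ are trivial on $\phi_q$.
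\item[(Q2)] For $W=V_y$ and $W=V_y^*(1)$, localization is an isomorphism
$$H^1_f(K,W)\simeq H^1_{\rm ur}(K_q,W)\oplus H^1_{\rm ur}(K_{q^c},W).$$
\item[(Q3)] $\det(\rho_Q(\phi_q)-1)\ne0$ in $\Lambda$, and $r_\sigma(\phi_q)$ has no eigenvalue $1$.
\end{itemize}
The last property holds because $g^a$ tends to $1$ in $r_\sigma$ and in each $\rho_Q\bmod\m^j$.

From now on we work with $\U(n+1)$ at level $Q\cup\{q\}$, and write $X_i=X_{q,i}$.

\subsubsection{A case of Ihara's lemma}
Put $\Omega=\prod_{i<j}(X_i-X_j)$.

\begin{lemma}\label{ihara}
The map $\sum_{w\in\mathfrak S_{n+1}}w\Omega:\hat M_{Q\cup\{q\}}/\m\to\hat M_Q/\m$ is nonzero.
\end{lemma}

\begin{proof}
By Lemma~\ref{patch}(ii), we may remove $Q$ from the level. Pair with $f_0$. In the limit, transposition inverts the $X_i$, so it multiplies $\Omega$ by a unit. It is thus enough to show that the $p$-adic sup norm of $\Omega f_0$ does not tend to $0$ with $N$. As $f$ is a fixed finite combination of translates of $f_0$, it suffices to show this for $\Omega f$.

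Normalize the Whittaker function of $f$ at $q_N$ by $W_f(1)=1$. By the Casselman--Shalika formula, for a Laurent polynomial $R$ in the $X_i$, the number $W_{Rf}(1)$ is the value at the Satake parameters of
$$\sum_w w\bigl(R\,X_1^{n}X_2^{n-1}\cdots X_n/\Omega\bigr).$$
These parameters tend to $1$, so $W_{\Omega f}(1)$ tends to $(n+1)!$ up to sign.

The $\overline\Z_p$-span of the mirabolic translates of a Whittaker function $W$ contains $W(1)$ times every integral Kirillov function compactly supported modulo the unipotent group \cite[\S3.1]{EH}. So some integral combination $f'$ of translates of $\Omega f$ at $q_N$ has a Kirillov function that is spherical, supported on the identity double coset, and equal to $W_{\Omega f}(1)$ at $1$.

By multiplicity one \cite{AGRS}, $\mathcal P$ is proportional at $q_N$ to the Rankin--Selberg integral at $1/2$. Therefore
$$\mathcal P(f')=W_{\Omega f}(1)\,L(\tfrac12,\pi^\vee_{q_N}\times\sigma_{q_N})^{-1}\,\mathcal P(f).$$
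By (Q1) and (Q3), the right side has a nonzero limit. The left side is a fixed finite linear combination of values of $f'$, so it is bounded by a constant times the norm of $\Omega f$.
\end{proof}

\subsubsection{Localization at $y$}
Divide $\hat M_{Q\cup\{q\}}$ by the $s_{q',n+1}$ for $q'\in Q$, by $s_{q,1}+s_{q,2}$, and by the $s_{q,i}$ for $i\ge3$. The quotient is complete and flat over $\Lambda[[s]]$, where $s=(Y_{q,1}-Y_{q,2})/2$. The power series ring over $\bT$ in the variables of $\Lambda$ acts on it, and maps onto $\Lambda$ by $\ev$.

If $\xi_1,\dots,\xi_l$ generate the maximal ideal of $\bT$, the kernel of this map is generated by the $\xi_i-\ev(\xi_i)$. This follows by iterating the expansion $z=z(x)+\sum\xi_iz_i$. Let $\cR$ be the henselization of the power series ring at the prime above $y$. Its maximal ideal is finitely generated, and its residue field is $k$.

Extend scalars to $\cR$, and take the summand $\cM$ on which the $X_i$ have a fixed residual ordering with $X_1=X_2=1$. The transposition $(12)$ acts on $\cM$, with eigenspaces $\cM^\pm$. It anticommutes with $s$ and with $X=(X_1-X_2)/2$.

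By Lemma~\ref{patch}(i) and Proposition~\ref{stable}(ii), the module
\begin{equation}\label{sph}
\cM^+/s\cM^-\ \text{ is finite free over }\Lambda_y^h,\text{ and }\cR\text{ acts on it through }\ev .
\end{equation}
Put $\bar\cM=\cM\otimes_\Lambda k$. It has no $s$-torsion, by flatness.

The map of Lemma~\ref{ihara} has values in a free $\Lambda$-module and is nonzero modulo $\m$, so it is nonzero at $y$. Modulo $s$, the other summands are translates of $\cM$ under $\mathfrak S_{n+1}$. Since $\Omega$ is $X$ times a polynomial invariant under $(12)$, we deduce
\begin{equation}\label{ih}
X\bar\cM^-\not\subset s\bar\cM^- .
\end{equation}

\subsubsection{A relation for $X/s$}
Let $J\subset\cR$ be generated by the $J_{i,n+1}$ with $i\le n$. Let $\bar\cR$ be the image of $\cR$ in $\End\bar\cM$, and $\mathfrak r$ its maximal ideal. Then $\bA\otimes\bar\cR$ is a generalized matrix algebra of type $(n,1)$ \cite[Ch.~1]{BCbook}. Its off-diagonal modules $B,C$ are finite, and $BC=J\bar\cR$.

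In this algebra $\phi_q$ and $\tau_q$ commute. Indeed, the remainder of $T^{\mathrm Nq-1}-1$ modulo $\prod(T-Y_{q,i})$ tends to $0$. After conjugation, their traceless parts on the two-dimensional block where $\phi_q$ is residually $1$ are
$$\Phi=\begin{pmatrix}a&b\\ *&-a\end{pmatrix},\qquad\Theta=\begin{pmatrix}a'&b'\\ *&-a'\end{pmatrix},\qquad a,a'\in\mathfrak r,\quad b,b'\in B .$$
The trace of $\phi_q^i\tau_q^j$ acts as $\sum_lX_l^iY_{q,l}^j$, because this sum is central in the Hecke algebra. Hence $\Theta^2=s^2$ and $\Phi\Theta=Xs$, and these two operators lie in $\bar\cR$. It follows that
\begin{equation}\label{comm}
s^2\,\Phi=(Xs)\,\Theta,\qquad s^2\in(a',J).
\end{equation}
The elements $(\phi_q^c)^{-1}$ and $(\tau_q^c)^{-1}$ have the same mixed traces. After another conjugation they give entries $b^*,b'^*\in B$ with $s^2b^*=(Xs)b'^*$.

Linear forms $B\to k$ inject into the extensions of $\psi$ by $\rho_y$ that satisfy the Selmer conditions away from $q,q^c$. By reciprocity and (Q2) for $V_y^*(1)$, such extensions are unramified at $q$ and $q^c$. Thus $b',b'^*\in\mathfrak rB$. By (Q2) for $V_y$ and Nakayama's lemma, $b$ and $b^*$ generate $B$. Hence
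$$s^2J\bar\cR\subset(Xs)\,\mathfrak rJ.$$
Let $\gamma=Xs/s^2$, acting on $\bar\cM^-[1/s^2]$. The determinant trick gives a polynomial
\begin{equation}\label{kill}
h(\gamma)=1+m_1\gamma+\dots+m_e\gamma^e,\qquad m_i\in\mathfrak r,\qquad h(\gamma)J=0 .
\end{equation}

Next we claim that $\mathfrak r=(a',J)$. A $k$-algebra map $\bar\cR/(a',J)\to k[\epsilon]$ gives polarized first-order deformations of $\rho_y$ and of $\psi$. They are pure, since the derivation has bounded denominators on $\bT$, being determined by its values on the $\xi_i$. They are unramified at $q$, and have constant inertia eigenvalues at $Q$.

These deformations are trivial, because $H^1_f(F,\ad\rho_y)=H^1_f(F,\delta)=0$. So the derivation kills all traces, and is zero. The claim follows, since $\mathfrak r$ is finitely generated.

Write $a=\gamma_0a'+j$ with $\gamma_0\in\bar\cR$ and $j\in J$. By \eqref{comm}, $\gamma a'=a$, that is, $(\gamma-\gamma_0)a'=j$. Hence
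$$\mathfrak r(\gamma-\gamma_0)\subset J[\gamma].$$
As $s^2\in\mathfrak r$ is invertible on $\bar\cM^-[1/s^2]$, \eqref{kill} gives $h(\gamma)(\gamma-\gamma_0)=0$. Therefore
\begin{equation}\label{key}
\gamma-\gamma_0=-\sum_{i\ge1} m_i\gamma^i(\gamma-\gamma_0)\ \in\ J[\gamma].
\end{equation}

\subsubsection{The contradiction}
Consider
$$\mathcal D=\cM^+[T]\big/\bigl((X-Ts)\cM^-[T]+s\cM^-\bigr).$$
Since $s$ is injective, the filtration by degree in $T$ has all its graded pieces isomorphic to $\cM^+/s\cM^-$.

By (Q3), Lemma~\ref{split} applies at a general arc and at level $Q\cup\{q\}$. It gives an element of $\bT$ that kills $J$ and has nonzero image under $\ev$. By \eqref{sph} this element is injective on $\mathcal D$. Hence $J\mathcal D=0$.

The rule $T^iv\mapsto\gamma^is^{-1}v$ defines an $\cR$-linear map $\mathcal D\to\bar\cM^-[1/s^2]/\bar\cM^-$. Its image contains the classes of all the $\gamma^i\bar\cM^-$. Thus $J\gamma^i\bar\cM^-\subset\bar\cM^-$ for all $i$. By \eqref{key}, $\gamma\bar\cM^-\subset\bar\cM^-$. This contradicts \eqref{ih}, and proves Proposition~\ref{twist}. \qed

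\subsection{End of the proof under (H1)--(H4)}
Suppose that $\rho$ is reducible. By Proposition~\ref{adj}, $\rho'$ has an irreducible subrepresentation $\rho_1$ that is not polarized, hence is isotropic. Let $n_1$ be its dimension, and put
$$W=\Hom(\rho'/\rho_1,\rho_1)\subset\ad\rho',\qquad W_0=W\cap cW,\qquad W_1=W+cW .$$
There is an exact sequence $0\to W_0\otimes\delta\to\mathrm{Ind}_K^FW\to W_1\to0$. The space $W_0$ is the tensor square of the space of $\rho_1$. By Proposition~\ref{adj}(i), each $c_v$ acts on it as minus the exchange of the two factors, with trace $-n_1$. So \eqref{euler} gives
$$\chi_K(W)=\chi_F(W_1)+\chi_F(W_0)-n_1[F:\Q].$$

On the other hand, the weights of $\tilde\rho$ fill the interval $[-\kappa,\kappa]$, and $\sum_{b=-\kappa}^\kappa\sgn(a-b)=2a$ for $a$ in this interval. The terms where $b$ is a weight of $\rho_1$ cancel in pairs when we sum over the weights $a$ of $\rho_1$. By \eqref{eulerK},
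$$\chi_K(W)+\sum_j\chi_K(\rho_1\psi_j^{-1})=-\sum_\tau\sum_{a\in\mathrm{HT}_\tau(\rho_1)}a=0 .$$
The last equality holds because $\det\rho_1$ is an algebraic character of weight $0$.

We now apply \eqref{sub} with Propositions~\ref{adj} and~\ref{twist}, and find
$$n_1[F:\Q]=\chi_F(W_1)+\chi_F(W_0)+\sum_j\chi_K(\rho_1\psi_j^{-1})\le2(n+n^2)+2\kappa+1<\nu .$$
This contradicts (H4). Hence $\rho$ is irreducible.

\subsection{Removal of the hypotheses}\label{removal}
A quadratic base change and a twist reduce the second assertion of Theorem~\ref{main} to the first \cite[Lemma~A.2.5]{BLGGT}. For $n\le2$, a reducible representation would be a sum of algebraic Hecke characters, contrary to Jacquet--Shalika. So let $n\ge3$. It suffices to prove irreducibility after any base change that keeps $\Pi$ cuspidal.

Suppose first that (H3) holds. It is unaffected by twists and by totally real extensions of $F$. Choose $\kappa$ and characters $\mu,\psi_j$ with the required polarizations and Hodge--Tate weights, by the lemma just cited. Make a solvable totally real base change with prescribed behaviour at finitely many places, linearly disjoint from a suitable field so that $\Pi$ stays cuspidal. This achieves (H1) and the ramification conditions of (H2).

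Next make a tower of quadratic extensions $F(\sqrt a)$, where $a$ is a totally positive prime element congruent to $1$ modulo a large modulus. Each step is ramified only at $(a)$, which splits in $K$. It preserves cuspidality, and it splits any prescribed finite set of places. Once the total degree is at least $\nu$, (H4) holds.

The multiplicity of $\rho\oplus\psi_j$ is governed by a product of local signs. For a fixed Whittaker datum, these are trivial at split places and at almost all others. Take the datum by base change, and split the remaining places in the last step. Each nontrivial sign is then repeated twice, so the multiplicity is $1$ and (H2) holds. The theorem is thus proved under (H3).

In general, let $F_1$ be the fixed field of the subgroup of $G_F$ generated by the complex conjugations and the kernel of the action on $\Sigma$. It is totally real and Galois over $F$, and the condition (H3) holds over it. Our compatible system is pure, regular, polarized and totally odd. By \cite[Thm.~2.1]{PT}, there is therefore a CM field $K'\supset KF_1$, Galois over $K$, over which it is a direct sum of the systems of polarizable cuspidal representations $\Pi_1,\dots,\Pi_r$.

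Each $\Pi_i$ satisfies (H3), so each $\rho_{\Pi_i,\lambda}$ is absolutely irreducible. These representations are distinct, by regularity. The group $\mathrm{Gal}(K'/K)$ permutes the systems of the $\Pi_i$. It does so transitively, since some member of the system of $\Pi$ is irreducible \cite[Thm.~1.7]{PT}. Hence $\rho_{\Pi,\lambda}$ is absolutely irreducible. \qed

\begin{thebibliography}{99}
\bibitem{AGRS} A. Aizenbud, D. Gourevitch, S. Rallis, G. Schiffmann, \emph{Multiplicity one theorems}, Ann. of Math. 172 (2010).
\bibitem{BLGGT} T. Barnet-Lamb, T. Gee, D. Geraghty, R. Taylor, \emph{Potential automorphy and change of weight}, Ann. of Math. 179 (2014).
\bibitem{BCbook} J. Bella\"iche, G. Chenevier, \emph{Families of Galois representations and Selmer groups}, Ast\'erisque 324 (2009).
\bibitem{BC} J. Bella\"iche, G. Chenevier, \emph{The sign of Galois representations attached to automorphic forms for unitary groups}, Compos. Math. 147 (2011); arXiv:0804.2860.
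\bibitem{BG} D. Blasius, L. Guerberoff, \emph{Complex conjugation and Shimura varieties}, Algebra Number Theory 11 (2017).
\bibitem{BH} G. B\"ockle, C.-Y. Hui, \emph{Weak abelian direct summands and irreducibility of Galois representations}, Math. Ann. (2025).
\bibitem{Car} A. Caraiani, \emph{Local-global compatibility and the action of monodromy on nearby cycles}, Duke Math. J. 161 (2012); \emph{Monodromy and local-global compatibility for $l=p$}, Algebra Number Theory 8 (2014).
\bibitem{Dai} B. Dai, \emph{Irreducibility of polarized automorphic Galois representations of type $G_2$}, arXiv:2611.39157.
\bibitem{Don} S. Donkin, \emph{Invariants of several matrices}, Invent. Math. 110 (1992).
\bibitem{DT} A. Dotto, J. Thorne, \emph{On the modularity of residually reducible Galois representations of rank 2}, arXiv:2610.41764.
\bibitem{EH} M. Emerton, D. Helm, \emph{The local Langlands correspondence for $\GL_n$ in families}, Ann. Sci. \'ENS 47 (2014).
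\bibitem{FW} Z. Feng, D. Whitmore, \emph{Irreducibility of polarized automorphic Galois representations in infinitely many dimensions}, arXiv:2507.22631.
\bibitem{Fl} M. Flach, \emph{A finiteness theorem for the symmetric square of an elliptic curve}, Invent. Math. 109 (1992).
\bibitem{HD} C. Halleck-Dub\'e, \emph{The weighted fundamental lemma for non-split groups}, arXiv:2611.26750.
\bibitem{Hui} C.-Y. Hui, \emph{Monodromy of subrepresentations and irreducibility of low degree automorphic Galois representations}, arXiv:2208.04002.
\bibitem{KMSW} T. Kaletha, A. M\'inguez, S. W. Shin, P.-J. White, \emph{Endoscopic classification of representations: inner forms of unitary groups}, arXiv:1409.3731.
\bibitem{KSZ} M. Kisin, S. W. Shin, Y. Zhu, \emph{The stable trace formula for Shimura varieties of abelian type}, arXiv:2110.05381.
\bibitem{Lab} J.-P. Labesse, \emph{Changement de base CM et s\'eries discr\`etes}, in On the stabilization of the trace formula, International Press, 2011.
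\bibitem{Liu} T. Liu, \emph{Torsion $p$-adic Galois representations and a conjecture of Fontaine}, Ann. Sci. \'ENS 40 (2007).
\bibitem{Mok} C. P. Mok, \emph{Endoscopic classification of representations of quasi-split unitary groups}, Mem. AMS 235 (2015).
\bibitem{Nek} J. Nekov\'a\v r, \emph{Selmer complexes}, Ast\'erisque 310 (2006).
\bibitem{NT} J. Newton, J. Thorne, \emph{Adjoint Selmer groups of automorphic Galois representations of unitary type}, arXiv:1912.11265.
\bibitem{Pan} L. Pan, \emph{The Fontaine--Mazur conjecture in the residually reducible case}, J. AMS 35 (2022).
\bibitem{PT} S. Patrikis, R. Taylor, \emph{Automorphy and irreducibility of some $l$-adic representations}, Compos. Math. 151 (2015).
\bibitem{Pra} D. Prasad, \emph{Relating invariant linear form and local epsilon factors via global methods}, Duke Math. J. 138 (2007).
\bibitem{SS} P. Scholze, S. W. Shin, \emph{On the cohomology of compact unitary group Shimura varieties at ramified split places}, J. AMS 26 (2013).
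\bibitem{Sha} A. Shavali, \emph{Irreducibility and monodromy of automorphic Galois representations of $\GL(4)$}, arXiv:2603.19768.
\bibitem{Sw} N. Sweeting, \emph{Kolyvagin's conjecture and patched Euler systems in anticyclotomic Iwasawa theory}, arXiv:2012.11771.
\bibitem{TY} R. Taylor, T. Yoshida, \emph{Compatibility of local and global Langlands correspondences}, J. AMS 20 (2007).
\bibitem{Xia} Y. Xia, \emph{Irreducibility of automorphic Galois representations of low dimensions}, Math. Ann. 374 (2019).
\end{thebibliography}
\end{document}
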